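\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{assum}{Assumption}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sy}{\mathcal S}
\newcommand{\sR}{\mathsf R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\lap}{\lessapprox}
\newcommand{\re}{\operatorname{Re}}

\title{The optimal loss in the Strichartz inequalities for the wave equation in domains of dimension three and four}
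\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many derivatives the Strichartz estimates for the Dirichlet wave equation can lose on a smooth compact manifold with boundary of dimension $d\ge3$. For a sharp admissible pair $(q,r)$ the answer is $\frac29(\frac14-\frac1r)_+$. This bound holds, up to $\ep$, with no hypothesis on the curvature of the boundary, and it is attained by every domain whose boundary contains a piece of a round cylinder.

We also prove that a single gliding point forces a loss of at least $\frac4{21}(\frac14-\frac1r)$ derivatives. This improves the lower bound $\frac16(\frac14-\frac1r)$ of Ivanovici.
\end{abstract}

Mathematics Subject Classification: 35L20, 58J45, 42B37.

\section{Introduction}
Let $(\Omega,g)$ be a smooth compact Riemannian manifold with boundary, of dimension $d\ge3$, and let $\Delta_g$ be its Dirichlet Laplacian. We study the solutions of
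\[
(\partial_t^2-\Delta_g)u=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\qquad u|_{\partial\Omega}=0 .
\]
A pair $q,r\in[2,\infty]$ is \emph{sharp admissible} if $\frac1q=\frac{d-1}2(\frac12-\frac1r)$, and we then put $\gamma=\frac{d+1}2(\frac12-\frac1r)$. The Strichartz inequality with a loss of $\beta$ derivatives is
\[
\|u\|_{L^q([0,1],L^r(\Omega))}\le C\big(\|u_0\|_{H^{\gamma+\beta}}+\|u_1\|_{H^{\gamma+\beta-1}}\big),
\]
where the Sobolev spaces are defined spectrally. Let $\beta(\Omega,r)$ be the infimum of the $\beta\ge0$ for which it holds. A dyadic decomposition shows that one gets the same infimum from
\begin{equation}\label{str}
\|e^{it\sqrt{-\Delta_g}}u_0\|_{L^q([0,1],L^r(\Omega))}\le C\la^{\gamma+\beta}\|u_0\|_{L^2},\qquad u_0=1_{[\la,2\la]}(\sqrt{-\Delta_g})u_0,\quad\la\ge1 .
\end{equation}
Ivanovici \cite{Iv2} proved that $\beta(\Omega,r)\ge\frac16(\frac14-\frac1r)$ as soon as $\partial\Omega$ has a gliding point, and asked for the sharp exponents. We improve her bound, and we compute the largest possible value of $\beta(\Omega,r)$.

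\medskip
Without boundary there is no loss, by the work of Kapitanski \cite{Ka} and of Mockenhaupt, Seeger and Sogge \cite{MSS}; see \cite{KT} for the endpoint. We use the following form, in which the cases $q=2$ follow from the others by the inequalities of H\"older and Bernstein.

\begin{prop}\label{closed}
On a closed manifold, \eqref{str} holds for every sharp admissible pair and every $\beta>0$.
\end{prop}

Smith and Sogge \cite{SS1} obtained the same estimates for strictly concave boundaries. For arbitrary boundaries, the spectral cluster bounds of \cite{SS2} led to the Strichartz estimates of Burq, Lebeau and Planchon \cite{BLP} and of Blair, Smith and Sogge \cite{BSS}, whose range has recently been enlarged in \cite{Cl}. These are scale-invariant estimates for pairs that are not sharp. The method of \cite{BSS} treats a wave meeting the boundary at an angle $\theta\ge\la^{-1/3}$ on time intervals of length $\theta$, and for sharp pairs it loses $\frac1{3q}$ derivatives.

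When the boundary is strictly convex one can follow the wave through many reflections. This was done by Ivanovici, Lebeau and Planchon \cite{ILP1,ILP3} in the Friedlander model, and by the same authors with Lascar \cite{ILLP} in general; see \cite{IS} for the Neumann condition. For $d=3$ they obtain $\beta(\Omega,r)\le\frac16(\frac12-\frac1r)$. On the negative side, the counterexamples of \cite{Iv1,Iv2} were improved in \cite{ILP2} in the two-dimensional model. For $d\ge3$ the construction of \cite{ILP2} gives $\frac16(\frac14-\frac1r)$ again.

\medskip
Let $x$ be the distance to $\partial\Omega$, and write the cometric as $\xi^2+|\eta|^2_{x,y}$ in boundary normal coordinates $(x,y)$. The hypothesis of \cite{Iv2} is the following.

\begin{assum}\label{gl}
There is a point $(y,\eta)\in T^*\partial\Omega$ at which $\partial_x|\eta|_{x,y}^2|_{x=0}>0$.
\end{assum}

Every smooth bounded domain of $\R^d$ satisfies it, at the point farthest from the origin. Our result is this.

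\begin{thm}\label{main}
Let $d\ge3$, let $(q,r)$ be sharp admissible, and put $\beta_0=\frac29(\frac14-\frac1r)_+$.
\begin{enumerate}
\item[(i)] For every $\Omega$ one has $\beta(\Omega,r)\le\beta_0$.
\item[(ii)] Under Assumption \ref{gl} one has $\beta(\Omega,r)\ge\frac4{21}(\frac14-\frac1r)$.
\item[(iii)] If $\Omega\subset\R^d$ coincides with the solid cylinder $\{x_1^2+x_2^2\le1\}$ near one of its boundary points, then $\beta(\Omega,r)=\beta_0$.
\end{enumerate}
\end{thm}

\begin{rmq}
By (i), the Euclidean estimates hold up to $\ep$ on every $\Omega$ when $r\le4$. This covers the $L^4$ estimate for $d=3$, and all pairs for $d\ge5$. So the restrictions $r>4$ and $d\le4$ in \cite{Iv2} are necessary for a power loss.
\end{rmq}

\begin{rmq}
We do not decide whether \eqref{str} holds at the exponent $\beta_0$ itself, and we treat neither $d=2$ nor pairs that are not sharp. For a given domain, such as the ball, we only know that the constant lies between $\frac4{21}$ and $\frac29$.
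\end{rmq}

The earlier counterexamples are products of a two-dimensional wave and a Gaussian. Ours are not. The frequency of a gallery mode is convex in the transversal frequency and concave in the index of the mode. A wave packet can be stretched along a null direction of this indefinite Hessian without spreading, and then some part of it touches the caustic at all times. Null directions are used in a similar way in \cite{RVV} for the nonelliptic Schr\"odinger equation.

The proof of (i) has three steps. We first cut phase space into boxes adapted to the size of the curvature. Except in convex boxes, the solution extends across the boundary and Proposition \ref{closed} applies. In a convex box we subtract an Airy parametrix of the type of Melrose \cite{Me} and Eskin \cite{Es}, and expand it in reflected waves as in \cite{ILLP,ILP2}. Its kernel is then split according to the size of a Hessian, as in \cite{PS}, and interpolation as in the Stein--Tomas theorem settles $r\le4$. For $r>4$ we apply the large values method of Hal\'asz and Montgomery \cite{Mo} twice, using that three points joined pairwise by rays are almost aligned.

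Section \ref{red} reduces (i) to convex boxes, and Section \ref{upper} proves it. Section \ref{counter} contains the counterexamples. The oscillatory integrals are estimated in the Appendix.

\paragraph{Conventions.} We fix a small $\ep>0$, on which implicit constants may depend. We write $A\lap B$ for $A\lesssim\la^{C\ep}B$ with $C$ independent of $\ep$. A term is \emph{negligible} if it is $O(\la^{-C})$ with $C$ as large as we wish; such terms are dropped. The function $\chi_0$ is a smooth even cutoff, decreasing on $\R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We use the semiclassical Weyl calculus \cite{Zw}, stationary phase with parameters and van der Corput's lemma \cite{Ho,St}. We also use the $L^2$ boundedness of oscillatory integral operators whose phase has a uniformly invertible mixed Hessian with bounded derivatives \cite{AF}.

\section{Reduction to the strictly convex case}\label{red}
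The function $\beta(\Omega,r)$ is convex in $1/r$ and vanishes at $r=2$. It is therefore enough to prove (i) for $r=4$ when $d=3,4$, and for $q=2$. In all these cases $q\le r$.

\subsection{Quasimodes and their extensions}
Our functions depend on a parameter $\tau\in[\la/2,3\la]$, and $L^2$ norms $\|\cdot\|$ include the integration in $\tau$. Put $h=1/\tau$, $P=-h^2\Delta_g-1$ and, for $\la^{-1}\lesssim\ell\lesssim1$,
\[
\N(w)=\la^{-\gamma}\Big\|\int e^{it\tau}w\,d\tau\Big\|_{L^q([0,1],L^r(\Omega))},\qquad\|w\|_\ell=\ell^{-1/2}\|w\|+\ell^{1/2}\la\|Pw\| .
\]
Since $d(\frac12-\frac1r)<2$, the inequalities of Bernstein in $t$ and of Sobolev give
\begin{equation}\label{sob}
\N(w)\lesssim\la^{1/2}\|w\|_{H^2_h(\Omega)} .
\end{equation}
Errors that are $O(h)$ in the semiclassical space $H_h^2$ are thus harmless.

\begin{lemma}\label{duh}
(a) If $w$ is defined on a closed manifold containing $\Omega$, then $\N(w)\lap\|w\|_\ell$.

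(b) If $w|_{\partial\Omega}=0$ and $\beta>\beta(\Omega,r)$, then $\N(w)\lesssim\la^\beta\|w\|_\ell$.

(c) If $\N(w)\lesssim\la^\beta\|w\|_1$ for all $w$ with $w|_{\partial\Omega}=0$, then \eqref{str} holds.
\end{lemma}
\begin{proof}
The part of $w$ on which $\sqrt{-\Delta_g}\notin[\la/4,4\la]$ has $H^2_h$ norm $\lesssim\|Pw\|$, so \eqref{sob} applies to it. For the rest, $u=\int e^{it\tau}w\,d\tau$ satisfies $\|u\|_{L^2}\lesssim\|w\|$ and $\|(D_t-\sqrt{-\Delta_g})u\|_{L^2}\lesssim\la\|Pw\|$. Use Duhamel's formula on each interval of length $\ell$, starting from a time at which $\|u(t)\|$ is minimal, and add the squares. This gives (a) and (b). For (c), multiply the solution by a function of $t$ with compactly supported Fourier transform.
\end{proof}

Let $E$ be a self-adjoint operator on a Hilbert space. Let $k(X)$, $|X|\lesssim1$, be self-adjoint, with $k$ and $k'$ bounded and $[E,k]=O(\hbar)$. Put
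\[
\sR=E-Xk,\qquad\tilde Q=(\hbar D_X)^2-\sR,\qquad\|w\|_{[\vt]}=\vt^{-1/2}\|w\|+\vt^{1/2}\hbar^{-1}\|\tilde Qw\| .
\]
The energy $e(X)=\|\hbar w'(X)\|^2+\langle\sR w,w\rangle$ satisfies
\begin{equation}\label{en}
e'=\langle\sR'w,w\rangle-2\re\langle\tilde Qw,w'\rangle .
\end{equation}

\begin{lemma}\label{ext}
Let $\hbar^{1/3}\lesssim\vt\lesssim1$. Let $w$ be defined for $X>0$, with spectrum in $|E|\lesssim\vt^2$. Then $w$ has an extension $\tilde w$, supported in $X\ge-c\vt^2$, with $\|\tilde w\|_{[\vt]}\lap\|w\|_{[\vt]}$, in each of the following cases:

(a) $w$ vanishes near $X=0$; \quad (b) the spectrum lies in $E\gtrsim\vt^2$;

(c) the spectrum lies in $-E\gtrsim\vt^2$ and $w(0)=0$; \quad (d) $\vt^3\lap\hbar$.
\end{lemma}
\begin{proof}
Case (a) is trivial. Let $\|w\|_{[\vt]}=1$. On an interval $I\subset[0,C\vt^2]$ of length $\sim\vt^2\gtrsim\hbar/\vt$, interpolation between $w$ and $\hbar^2w''=-\sR w-\tilde Qw$ gives
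\begin{equation}\label{der}
\|\hbar w'\|_{L^2(I)}\lesssim\vt\|w\|_{L^2(I)}+\vt^{-1}\|\tilde Qw\|_{L^2(I)} .
\end{equation}
So cutoffs in $X/\vt^2$ are bounded for $\|\cdot\|_{[\vt]}$, and by (a) we may assume that $w$ is supported in $X\le c\vt^2$.

In case (c) we have $\vt^2\|w\|^2\lesssim\langle\tilde Qw,w\rangle$. Hence in cases (c) and (d) we have $\vt^2\|w\|+\|\hbar^2w''\|\lap\hbar\vt^{-1/2}$, and we take $\tilde w(-X)=3w(X)-2w(2X)$.

In case (b), \eqref{en} and \eqref{der} give $e(0)\lesssim\vt$. Choose a cutoff $\chi(E/\vt^2)$ equal to $1$ on the spectrum of $w$, and a spectral projector $\Pi$ on a set $E\sim\vt^2$ containing its support. For $-c\vt^2\le X\le0$ solve $(\hbar D_X)^2v=\Pi\sR\Pi v$ with the Cauchy data of $w$. Since $\Pi\sR\Pi\sim\vt^2\Pi$, Gronwall's lemma gives $\|\hbar v'(X)\|^2+\vt^2\|v(X)\|^2\lesssim\vt$. Moreover $\tilde Q\chi v=X[k,\chi]v=O(\hbar\|v\|)$. We take $\tilde w=\chi_0(2X/c\vt^2)\chi v$ for $X<0$.
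\end{proof}

\subsection{Decomposition near a glancing point}
Let $w|_{\partial\Omega}=0$ and $\|w\|_1\le1$. We must prove $\N(w)\lap\la^{\beta_0}$. On half-densities $P=(hD_x)^2+(|\eta|^2_{x,y}-1)^w+O(h)$, and we may use a tangential microlocal partition of unity. The interior part is handled by Lemma \ref{duh}(a). The part where $|\eta|\ge1+c$ is $O(h)$ in $H_h^2$. The part where $|\eta|\le1-c$ extends by Lemma \ref{ext}(b), with $\vt=1$ and $E=1+h^2\Delta_{\partial\Omega}$. There remains a small neighbourhood of a point where $|\eta|=1$.

Choose $y=(y_1,y')$ so that the geodesic of $\partial\Omega$ through this point is transversal to $\{y_1=0\}$. Let $\phi_0(y,E,H)$, $H\in\R^{d-2}$, solve $1-|\partial_y\phi_0|_{0,y}^2=E$, with Cauchy data $y'\cdot H+\phi_1(y')$ on $\{y_1=0\}$. With $(s,Y)=\partial_{E,H}\phi_0$ we get symplectic coordinates $(s,Y,E,H)$. For $E=0$, the geodesics are the curves on which $(Y,H)$ is constant, and $\partial_s\phi_0=-2$ along them. Put
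\[
Uw=(2\pi h)^{1-d}\int e^{i(\phi_0(y,E,H)-sE-Y\cdot H)/h}a_0(y,E,H)\,w\,ds\,dY\,dE\,dH ,
\]
where $a_0$ is a cutoff times $|\det\partial_y\partial_{E,H}\phi_0|^{1/2}$. Then $UU^*=1+O(h)$ microlocally, and Egorov's theorem gives
\[
PU=UQ+O(h),\qquad Q=(hD_x)^2-hD_s+xk^w .
\]
Here $k\in C_c^\infty$ is real, and $xk=|\eta|^2_{x,y}-|\eta|^2_{0,y}$ on the support of $a_0$. We replace $w$ by $U^*w$, and from now on form $\|\cdot\|_\ell$ with $Q$. Let $\ell_0=\la^{-\ep}$. At the cost of a factor $\la^{C\ep}$, we may assume that $w$ is supported in $x\le\ell_0$ and microlocalized in $|s-s_0|\le\ell_0$, $|E|\le1$.

Let $\kappa(s,Y,H)=k|_{x=E=0}$, and fix an integer $M>1/\ep$. For $\ell\le\ell_0$ put
\[
\kappa_\ell'=\Big(\sum_{1\le j<M}(\ell^j\partial_s^j\kappa)^2\Big)^{1/2},\quad\kappa_\ell=(\kappa^2+\kappa_\ell'^2)^{1/2},\quad D_\ell=\Big(\frac{x^4}{\ell^8}+\frac{E^2}{\ell^4}+\frac{\la^{2\ep}}{\la^2\ell^6}\Big)^{1/4}.
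\]
Consider parameters $(K,\ell)$ with $K\ell\lesssim1$ and $\Lambda:=\la K^2\ell^3\gtrsim\la^\ep$. Let $\Sy(K,\ell)$ be the class of symbols that are bounded, with all derivatives, in the variables
\[
x/(K\ell^2),\qquad s/\ell,\qquad E/(K\ell)^2,\qquad (Y,H)/(K\ell).
\]
Let $\Gamma(K,\ell)$ be the region where $|s-s_0|\lesssim\ell_0$ and $\kappa_\ell+D_\ell\lesssim K$. Let $\Gamma'(K,\ell)$ be its part where $\kappa'_\ell\gtrsim K$. The implicit constants are arbitrary but fixed. On $\Gamma(K,\ell)$ the functions $k/K$ and $\ell^j\partial_s^j\kappa/K$ belong to $\Sy(K,\ell)$, and $k-\kappa=O(K\ell)$.

In the variables $X=x/(K\ell^2)$, $S=s/\ell$, $\tilde Y=Y/(K\ell^{3/2})$, the class $\Sy(K,\ell)$ consists of ordinary symbols with Planck constant $\hbar=h/(K^2\ell^3)\sim1/\Lambda$. Moreover
\begin{equation}\label{resc}
(K\ell)^{-2}Q=(\hbar D_X)^2-\tilde E+X(k/K)^w,\qquad\tilde E=\hbar D_S .
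\end{equation}
Let $\chi,\tilde\chi\in\Sy(K,\ell)$ be supported in $\Gamma(K,\ell)$, with $\tilde\chi=1$ near the support of $\chi$. The commutator of \eqref{resc} with $\chi^w$ has the form $\hbar(\chi_a^w+\chi_b^w\hbar D_X)$. We estimate $\|\chi_b^w\hbar D_Xw\|^2$ by integrating by parts and using the equation, and get
\begin{equation}\label{com}
\|\chi^ww\|_\ell\lesssim\ell^{-1/2}\|\tilde\chi^ww\|+\|w\|_1 .
\end{equation}

The next lemma says that the wave spends a time $\lap\ell$ in the region where the curvature varies on the scale $\ell$.

\begin{lemma}\label{carl}
If $\chi\in\Sy(K,\ell)$ is supported in $\Gamma'(K,\ell)$, then $\|\chi^ww\|_\ell\lap1$.
\end{lemma}
\begin{proof}
By \eqref{com} it suffices to bound $\ell^{-1/2}\|\chi^ww\|$. Let $R=\la^{\ep/M}$. The claim is trivial if $R\ell\ge\ell_0$. We deduce it for $\ell$ from the claim for $\ell_*=R\ell$, losing a factor $O(\log\la)$. The number of steps is bounded, so this proves the lemma.

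On $\Gamma'(K,\ell)$ we have $K\lesssim\kappa_{\ell_*}\sim\kappa'_{\ell_*}\lesssim R^MK$. After a dyadic partition we may assume $\kappa_{\ell_*}\sim K_*$ on the support of $\chi$. Take $\chi_*\in\Sy(K_*,\ell_*)$, supported in $\Gamma'(K_*,\ell_*)$ and equal to $1$ near that support. Let $w_*=\chi_*^ww$.

Choose a real $\chi_2(s,Y,H)\in\Sy(K,\ell)$, equal to $1$ near the support of $\chi$ and supported where $|s-s_0|\lesssim\ell_0$ and $\kappa_\ell\sim\kappa_\ell'\sim K$. Fix $(Y,H)$, and let $p$ be the Taylor polynomial of $\kappa$ at $s_0$ of degree $M-1$. Since $\ell_0^M\ll K$, on the support of $\chi_2$ we have $\sum_{j\ge1}\ell^j|p^{(j)}|\gtrsim K\gtrsim|p|$. This forces $s$ to lie within $O(\ell)$ of a complex root of $p$. Therefore $G=\ell^{-1}\int_{-\infty}^s\chi_2^2\,ds$ belongs to $\Sy(K,\ell)$. We have
\[
\frac ih[Q,G^w]=-\ell^{-1}(\chi_2^2)^w+x\,\frac ih[k^w,G^w].
\]
On the support of $w_*$ the last term is $O(K_*\ell_*^2/K\ell)=O(R^{M+1}\ell_*)=O(\ell_*^{-1})$. Also $(\chi_2^2)^w=(\chi_2^w)^2+O(h/K^2\ell^2)$, and $h/K^2\ell^2\lesssim\ell$. Pairing with $w_*$, which vanishes at $x=0$, we obtain
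\[
\ell^{-1}\|\chi_2^ww_*\|^2\lesssim\ell_*^{-1}\|w_*\|^2+\la\|Qw_*\|\,\|w_*\|\lesssim\|w_*\|_{\ell_*}^2 .
\]
Finally $\chi^ww=\chi^w\chi_2^ww_*$, up to a negligible term.
\end{proof}

Put $\alpha_\ell=\chi_0(D_\ell/\kappa_\ell)$ and $\alpha'_\ell=\chi_0(\kappa_\ell/2\kappa)$. Since $\alpha_\ell=0$ for $\ell\le\la^{-1/3}$, we have, summing over $\ell=2^{-n}\ell_0$,
\[
1=(1-\alpha_{\ell_0})+\alpha_{\ell_0}\alpha'_{\ell_0}+\sum_\ell\Big((\alpha_\ell-\alpha_{\ell/2})(1-\alpha_\ell')+\alpha_{\ell/2}(\alpha'_{\ell/2}-\alpha_\ell')\Big).
\]
We split each term according to the dyadic size $K$ of $(\kappa_\ell^4+D_\ell^4)^{1/4}$, and localize to $|s-s_0|\lesssim\ell_0$. The terms of the sum are then supported in $\Gamma'(K,\ell)$. So $w$ is a sum of $O(\log^2\la)$ functions $\chi^ww$ with $\|\chi^ww\|_\ell\lap1$, and on the support of each $\chi$ either
\[
\text{(A)}\quad D_\ell\sim K\qquad\text{or}\qquad\text{(B)}\quad|\kappa|\sim K .
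\]
In case (B) we have $K\lesssim1$. By a further splitting, and a change of $K$, we arrange that $\kappa/K$ is within $\ep/100$ of $1$ or of $-1$.

\subsection{Estimates in a box}\label{box}
Fix one of these pieces and call it $w$. We use the variables of \eqref{resc}, and from now on $\|\cdot\|$ denotes $\ell^{-1/2}$ times the original norm. Let $\chi_1\in\Sy(K,\ell)$ be independent of $x$ and equal to $1$ near the support of $\chi$. Let $\tilde k\in\Sy(K,\ell)$ be real and equal to $k/K$ near the support of $\chi_1$, for $|X|\lesssim1$. In case (B) we can take $\tilde k$ everywhere within $\ep/50$ of $\pm1$, with $\partial_X\tilde k=o(1)$.

Put $\tilde Q=(\hbar D_X)^2-\tilde E+X\tilde k^w$ and $\N_*(v)=\N(U\chi_1^wv)$. We have $\|w\|_{[1]}\lap1$, and we normalize $\|w\|_{[1]}\le1$. For $v$ defined on the whole line and supported in $|X|\lesssim1$, Lemma \ref{duh}(a) gives
\begin{equation}\label{free}
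\N_*(v)\lap\|v\|_{[\vt]},\qquad\Lambda^{-1}\le\vt\lesssim1 .
\end{equation}
In case (A), either $X+|\tilde E|\gtrsim1$ or $\Lambda\sim\la^\ep$. Lemma \ref{ext} with $\vt=1$ and \eqref{free} then give $\N_*(w)\lap1$.

\begin{lemma}
If $\tilde k$ is close to $-1$, then $\N_*(w)\lap1$.
\end{lemma}
\begin{proof}
Let $\mathsf n(\vt)=\vt^{-1}\|1_{X\le\vt^2}1_{|\tilde E|\le\vt^2}w\|^2$. It suffices to prove $\mathsf n(\vt)\lap1$ for $\vt\ge\Lambda^{-1/3}$. Indeed, decompose $w$ into pieces where $X+|\tilde E|\sim\vt^2$, and a last piece where $X+|\tilde E|\lesssim\Lambda^{-2/3}$. By \eqref{der} they satisfy $\|\cdot\|_{[\vt]}\lap1$, and Lemma \ref{ext} applies to them.

Let $R=\la^\ep$ and $R\vt\le1$, and put $v=\chi_0(X/R^2\vt^2)\chi_0(\tilde E/\vt^2)w$. Write $\mathsf n_1=1+\mathsf n(2R\vt)$. By \eqref{der}, $\tilde Qv=f_1+f_2$, where $f_2$ is supported in $X\sim R^2\vt^2$ and
\[
\|f_1\|\lesssim\hbar R^2,\qquad\|f_2\|\lesssim\hbar(R\vt)^{-1/2}\mathsf n_1^{1/2},\qquad\|\hbar v'\|\lesssim R\vt\min\big(1,(R\vt\,\mathsf n_1)^{1/2}\big).
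\]
Take $g=(X+C_0\vt^2)^{-1/2+\ep}$ with $C_0$ large. We integrate the derivative of $ge-\hbar^2g'\re\langle v',v\rangle+\frac12\hbar^2g''\|v\|^2$, which is nonnegative at $X=0$, and get
\[
\int_0^\infty\big\langle(g\sR'+2g'\sR+\tfrac12\hbar^2g''')v,v\big\rangle\,dX\le\re\int_0^\infty\langle\tilde Qv,2gv'-g'v\rangle\,dX .
\]
Since $|\sR'-1|\le\ep/10$, the left side is at least $\frac\ep2\int g\|v\|^2\gtrsim\vt^{2\ep}\mathsf n(\vt)$. The right side is $\lesssim R^3\vt^{2\ep}+(R\vt)^{2\ep}\mathsf n_1$. Thus $\mathsf n(\vt)\lesssim R^{2\ep}\mathsf n(2R\vt)+R^3$, and we iterate this $O(1/\ep)$ times.
\end{proof}

Now let $\tilde k$ be close to $1$. As $q,r\ge2$, the square of $\N_*(w)$ is at most the sum of the squares of the norms on the slabs $|y_1-i\ell|\le\ell$. On such a slab we may replace $w$ by $\chi_0((y_1-i\ell)/2\ell)^ww$, where $y_1$ is viewed as a function of $(s,Y,E,H)$. These symbols lie in $\Sy(K,\ell)$ and have bounded overlap, so the norms $\|\cdot\|_{[1]}$ of these functions are square summable. We may thus assume that $w$ is microlocalized in one slab.

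Decompose $w$ into pieces $v$ on which $\pm\tilde E\sim\vt^2$, with $\vt\gtrsim\Lambda^{-1/3}$, and a last piece on which $|\tilde E|\lesssim\vt^2$, $\vt=\Lambda^{-1/3}$. We claim that
\begin{equation}\label{v}
\|v\|+\hbar^{-1}\|\tilde Qv\|+\vt^{-1}\|\hbar v'\|\lesssim1 .
\end{equation}
Let $v=v_1,v_2,v_3,v_4$ be defined by nested cutoffs in $\tilde E/\vt^2$. Commuting gives $\|\tilde Qv_i\|\lesssim\hbar+\hbar\vt^{-2}\|Xv_{i+1}\|$, and pairing $\tilde Qv_i$ with $Xv_i$ gives $\|Xv_i\|\lesssim\vt^2+\|\tilde Qv_i\|$. Since $\hbar\vt^{-2}\lesssim\hbar^{1/3}$ and $\|Xv_4\|\lesssim1$, we get $\|Xv_2\|\lesssim\vt^2$ and $\|\tilde Qv\|\lesssim\hbar$. Pairing $\tilde Qv$ with $v$ completes \eqref{v}.

If $-\tilde E\sim\vt^2$, this pairing also gives $\|v\|\lesssim\hbar\vt^{-2}\lesssim\vt$. In that case, and also when $\vt\ge\la^{-20\ep}$, we have $\|v\|_{[\vt]}\lap1$ and Lemma \ref{ext} applies. So Theorem \ref{main}(i) follows from the next statement.

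\begin{thm}\label{convex}
Let $\tilde k$ be close to $1$, and let $\Lambda^{-1/3}\le\vt\le\la^{-20\ep}$. Let $v$ satisfy \eqref{v} and $v(0)=0$, and be microlocalized in one slab. Assume that its spectrum lies in $\tilde E\sim\vt^2$, or that it lies in $|\tilde E|\lesssim\vt^2$ and $\vt\sim\Lambda^{-1/3}$. Then $\N_*(v)\lap\la^{\beta_0}$.
\end{thm}

\section{Proof of Theorem \ref{convex}}\label{upper}
\subsection{Choice of an approximate solution}
We write $\omega=K\ell^{3/2}\tilde\omega$ for the value of $H$, and introduce two real variables $a$ and $\sigma$. A function is \emph{slow} if it is bounded, with all derivatives, in $X$, $a$, $\sigma$, $\tau/\la$, $s/\ell$ and $(Y,\omega)/(K\ell)$, on a fixed large multiple of the slab. Differentiating a slow function in $\tilde Y$ or $\tilde\omega$ gains $\ell^{1/2}$. Let $\tilde p$ be the symbol of $\tilde Q$, and let $\mathsf c=\tilde k^{1/3}|_{X=\tilde E=0}$.

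\begin{lemma}
For every $m$ there are polynomials in $(X,a)$ with slow coefficients,
\[
\psi=a\varsigma+\dots,\qquad\zeta=\mathsf cX-a+\dots,\qquad\text{with}\quad\partial_S\varsigma=\mathsf c^2,\quad\zeta|_{X=0}=-a,
\]
such that $\Phi=\tilde Y\cdot\tilde\omega+\psi+\sigma\zeta+\sigma^3/3$ satisfies $\tilde p(d\Phi)=(\sigma^2+\zeta)e_0+O((|X|+|a|+\sigma^2)^m)$ with $e_0$ slow. The dots stand for terms of degree at least $2$.
\end{lemma}
\begin{proof}
Replacing $\sigma^2$ by $-\zeta$, we reduce the Taylor series of $\tilde k$ at $d\Phi$ to $k_0+\sigma k_1$. We must solve, as formal series in $(X,a)$,
\[
\psi_X^2-\zeta\zeta_X^2-\psi_S+Xk_0=0,\qquad2\psi_X\zeta_X-\zeta_S+Xk_1=0 .
\]
The terms $\psi_1=a\varsigma$ and $\zeta_1=\mathsf cX-a$ solve these in degrees $1$ and $0$ respectively. Suppose the terms of degree less than $n$ are known. The second equation in degree $n-1$ determines $2\mathsf c\,\partial_X\psi_n$, hence $\psi_n$ up to a term $\varsigma_na^n$. The first equation in degree $n$ then prescribes
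\[
\mathsf c^2\zeta_n+2\mathsf c\,\zeta_1\partial_X\zeta_n+a^n\partial_S\varsigma_n .
\]
The operator acting on $\zeta_n$ multiplies $\zeta_1^ia^{n-i}$ by $\mathsf c^2(1+2i)$. So we can solve for $\zeta_n$, and choose $\partial_S\varsigma_n$ so that $\zeta_n|_{X=0}=0$. We integrate in $S$ from the middle of the slab.
\end{proof}

We shall only need errors $O(\hbar)$, so no transport equation has to be solved. For $b$ slow, supported in the slab and in a small neighbourhood of $X=a=\sigma=0$, put
\[
\U_bF=(2\pi\hbar)^{-d/2}\int e^{i\Phi/\hbar}\,b\,F(\sigma,a,\tilde\omega)\,d\sigma\,da\,d\tilde\omega .
\]
The mixed Hessian of $\Phi$ is close to the identity. We apply $\tilde Q$ under the integral, take $m$ large, and integrate by parts using $\partial_\sigma\Phi=\sigma^2+\zeta$. In the region $|X|+|a|+\sigma^2\le\la^{-\ep}$ this gives
\begin{equation}\label{Ub}
\|\U_bF\|\lesssim\|F\|,\qquad\tilde Q\,\U_bF=\hbar\,(\U_{b'}F+\U_{b''}\partial_\sigma F).
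\end{equation}
Let $\mu=\Lambda\vt^3$, $\rho_0=\la^\ep\mu^{-1/3}$ and $R=C(1+\rho_0)$ with $C$ large. For $F(a,\tilde\omega)$ supported in $|a|\lesssim\vt^2$, define
\[
\A_bF=\chi_0(X/R^3\vt^2)\,\U_b\big(\chi_0(\sigma/R\vt)F\big).
\]
For $X\ge0$ both cutoffs only affect a region where $|\partial_\sigma\Phi|\gtrsim R^2\vt^2$, and $\mu R^3\ge\la^{3\ep}$. So their effect is negligible. Since $\partial_X\Phi=O(|X|+|a|+|\sigma|)$, we get, on $X>0$,
\begin{equation}\label{Ab}
\|\A_bF\|+\hbar^{-1}\|\tilde Q\A_bF\|+\vt^{-1}\|\hbar\partial_X\A_bF\|\lap\vt^{1/2}\|F\| .
\end{equation}

\subsection{The boundary condition}
We recall the following facts from \cite[Lemma 1]{ILP2} and \cite[Ch.~11]{Ol}. One has $Ai(-z)=\mathsf m(z)\sin\frac12L(z)$, where $\mathsf m>0$ and $L$ increases from $0$ to $\infty$ on $\R$. For $z\ge-C$, $\mathsf m$ and $L'$ are elliptic symbols of orders $-\frac14$ and $\frac12$. For $z\ge1$, $L(z)-\frac43z^{3/2}-\frac\pi2$ is a symbol of order $-\frac32$.

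Write $L$ for $L(\hbar^{-2/3}a)$, and let $\mathsf d$ be its distance to $\{2\pi,4\pi,\dots\}$. Put
\[
\sA=(2\pi)^{1/2}\hbar^{-1/6}Ai(-\hbar^{-2/3}a),\qquad\sA_1=(2\pi)^{1/2}\hbar^{1/6}Ai'(-\hbar^{-2/3}a).
\]
Let $\mathcal I$ be the range $a\sim\vt^2$, or $|a|\lesssim\vt^2$ if $\vt\sim\Lambda^{-1/3}$. On $\mathcal I$ we have $|\sA|\sim\vt^{-1/2}\mathsf d$. Where also $\mathsf d\le c$, we have $a\sim\vt^2$ and $|\sA_1|\sim\vt^{1/2}$.

\begin{prop}\label{bc}
There are $b$ and $F=\sum F_{N_0}$, the sum being over dyadic $1\le N_0\le1/\vt$, such that $\N_*(v-\A_bF)\lap1$. Each $F_{N_0}$ is supported where $a\sim\vt^2$ and $\mathsf d\le1/N_0$, and $\|F_{N_0}\|\lap N_0^{1/2}$.
\end{prop}
\begin{proof}
Let $J_bF=(2\pi\hbar)^{-(d-1)/2}\int e^{i(\tilde Y\cdot\tilde\omega+\psi)/\hbar}bF\,da\,d\tilde\omega$, taken at $X=0$. If $b$ does not depend on $\sigma$ near $\sigma=0$, then at $X=0$
\[
\A_bF=J_b(\sA F),\qquad\hbar\partial_X\A_bF=J_{b\zeta_X}(\sA_1F)+O(\vt^2\|\sA F\|).
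\]
Let $f=\hbar v'(0)$. By \eqref{en} and \eqref{v}, $\|f\|\lesssim1$. Let $b_0$ be a cutoff times the square root of the mixed Hessian determinant of the phase of $J=J_{b_0}$. Then $JJ^*f=f+O(\hbar)$. Since $\partial_S\psi=\mathsf c^2a+O(a^2)$ at $X=0$, integration by parts in $S$ shows that $g=J^*f$ is negligible outside $\mathcal I$.

For any $F$ supported in $\mathcal I$, Green's formula reads
\[
\langle\tilde Qv,\A_{b_0}F\rangle-\langle v,\tilde Q\A_{b_0}F\rangle=\hbar\langle\sA g,F\rangle .
\]
With \eqref{v} and \eqref{Ab} it gives $\|\sA g\|\lap\vt^{1/2}$, that is, $\|\mathsf dg\|\lap\vt$.

Now take $b=b_0/\zeta_X$ and $F=1_{\mathcal I}1_{\mathsf d\le c}\,g/\sA_1$. Then $\|F\|\lesssim\vt^{-1/2}$ and $\|\mathsf dF\|\lap\vt^{1/2}$. A dyadic decomposition in $\mathsf d$ gives the $F_{N_0}$. The difference $v_1=v-\A_bF$ satisfies \eqref{v} up to a factor $\la^{C\ep}$, and
\[
\|\hbar v_1'(0)\|\lap\vt,\qquad\|v_1(0)\|\lap1 .
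\]
Since $\partial_S\Phi=\mathsf c^2a+o(\vt^2)$ on the support of the integrand, $v_1$ has the same type of spectral localization as $v$. Hence its energy satisfies $|e(0)|\lap\vt^2$. We integrate \eqref{en} and use $\sR'\le-\frac12$:
\[
\|v_1\|^2\lesssim|e(0)|+\hbar^{-1}\|\tilde Qv_1\|\,\|\hbar v_1'\|\lap\vt .
\]
So $\|v_1\|_{[\vt]}\lap1$, and Lemma \ref{ext}(b) or (d) applies.
\end{proof}

\subsection{Main properties of the parametrix}
We now replace $(X,a,\sigma)$ by $(\vt^2X,\vt^2a,\vt\sigma)$, and return to the physical point $z=(t,x,y)$. The angle of incidence and the length of one bounce are
\[
\theta=K\ell\vt,\qquad\varpi=\ell\vt .
\]
Thus $x=\theta\varpi X$ and $\mu_\tau:=\tau\theta^2\varpi\sim\mu$. We put $\nu=\omega/\theta$ and $\phi_0(y,\omega)=\phi_0(y,0,\omega)$. Slow functions are evaluated at $(s,Y)=\partial_{E,H}\phi_0(y,0,\omega)$, and differentiating them in $\nu$ gains $\vt$. Let $T$ be the operator $\int e^{it\tau}U\chi_1^w\chi_0(X/R^3)\U_b(\cdot)\,d\tau$, with a smooth cutoff to $a\sim1$, $\tau\sim\la$, and with the variables $(a,\omega)$ changed unitarily.

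\begin{lemma}
For $F$ supported in $|\sigma|\le2R$ one has $TF=(\varpi\la^d\theta^3)^{1/2}\int e^{i\mu_\tau W}bF\,d\sigma\,da\,d\omega\,d\tau$, where
\begin{equation}\label{W}
W=\frac{t+\phi_0(y,\omega)}{\theta^2\varpi}+\frac{a\varsigma}\vt+\frac{\sigma^3}3+\sigma(\mathsf cX-a)+\vt e_1+\vt^2e_2 .
\end{equation}
Here $b,e_1,e_2$ are slow, $e_1$ does not depend on $\sigma$, and $e_2$ vanishes at $\sigma=0$. If $\rho_0\ge1$, the bounds on $e_1,e_2$ carry a factor $R^7$.
\end{lemma}
\begin{proof}
The operator $\chi_1^w$ only changes the amplitude. In the integral defining $U$, we centre the variables at $(s,Y)(y,\omega)$, $E=0$, $H=\omega$, and rescale them as in \eqref{resc}. Call them $\alpha$ (positions) and $\alpha^*$ (frequencies). The phase becomes
\[
\phi_0(y,\omega)/h+\hbar^{-1}\big(-\alpha\cdot\alpha^*+\phi_2(\alpha^*)+\Phi_1\big),\qquad\Phi_1=\Phi-\tilde Y\cdot\tilde\omega .
\]
The function $\phi_2$ vanishes to second order at $0$, and its derivatives of order $\ge2$ are bounded. Also $\partial_\alpha\Phi_1$ is $O(\vt^2)$, and is independent of $\sigma$ up to $O(\vt^3)$. There is thus a unique critical point, and it is uniformly nondegenerate. The critical value is $\Phi_1|_{\alpha=0}$ plus a quantity vanishing to second order in $\partial_\alpha\Phi_1|_{\alpha=0}$. This gives \eqref{W}.
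\end{proof}

With slow errors, and with $\sM=\partial_\omega^2\phi_0$, we have
\begin{equation}\label{dW}
\partial_aW=\frac\varsigma\vt-\sigma+O(\vt),\quad\partial_\nu W=\frac Y{\theta\varpi}+O(1),\quad\partial_a\partial_\nu W=O(1),\quad\partial_\nu^2W=\frac\sM\varpi+O(\vt).
\end{equation}
Differentiating the eikonal equation twice gives
\begin{equation}\label{M}
\partial_s\sM=2\big(\langle dY_i,dY_k\rangle\big)_{i,k}>0 .
\end{equation}

We split $\chi_0(\sigma/R)$ into $O(\log\la)$ windows $\chi_\rho(\sigma)$. The \emph{central} window is supported in $|\sigma|\lesssim\rho=\rho_0$. Each of the others is supported in an interval of length $c_0\rho$ on which $|\sigma|\sim\rho$, where $\rho_0\le\rho\lesssim1$ and $c_0$ is a small constant. If $\rho_0\ge1$ there is only the central window, and we put $\rho=1$.

Let $T_\rho F=T(\chi_\rho F)$ for $F=F(a,\omega,\tau)$. By \eqref{Ub}, and by \eqref{free} with $\rho\vt$ in place of $\vt$,
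\begin{equation}\label{T}
\|T\|_{L^2\to L^2}^2\lesssim\varpi,\qquad\|T_\rho\|^2_{L^2\to L^2}\lap\rho\varpi,\qquad\|T_\rho\|_{L^2\to L^qL^r}\lap\la^\gamma .
\end{equation}
Here the derivative of the cutoff in $X$ is negligible, as before.

Fix $N_0$ and a window. Choose $\varphi\in C_c^\infty$ with $\hat\varphi\ge0$ and $\hat\varphi\ge1$ on $[-1,1]$, and put $m=\sum_j\varphi(j/N_0)e^{ijL}$. By Poisson's formula $m\ge0$, and $m\ge N_0$ on the support of $F_{N_0}$. In view of Proposition \ref{bc}, it remains to prove
\begin{equation}\label{goal}
\|\K\|_{L^{q'}L^{r'}\to L^qL^r}\lap\la^{2\gamma+2\beta_0},\qquad\K=T_\rho mT_\rho^* .
\end{equation}
We decompose $m$ smoothly into the terms $|j|\lesssim\la^{20\ep}$ and sums $m_N$ over $|j|\sim N$, where $\la^{20\ep}\le N\lesssim1/\vt$. Let $\K_N=T_\rho m_NT_\rho^*$. By \eqref{T}, the first part has norm $\lap\la^{2\gamma}$, and
\begin{equation}\label{triv}
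\|\K_N\|_{L^{q'}L^{r'}\to L^qL^r}\lap N\la^{2\gamma}.
\end{equation}

Let $\D=\la^d(\la N\varpi)^{-(d-1)/2}$ be the free dispersive bound at time $N\varpi$. We say that an operator has \emph{type} $(A,B)$ if:
\begin{itemize}
\item its kernel is $\lap A\D$, and is negligible unless $|t-t'|\lesssim N\varpi\sim|y-y'|$;
\item its norm on $L^2(dt\,dx\,dy)$ is $\lap BN\varpi$.
\end{itemize}

Let $W_0=W|_{\sigma=0}$, $Z=\partial_\sigma W|_{\sigma=0}$ and $G_j=W_0(z)-W_0(z')+\frac43ja^{3/2}$. Given $\rho_1\ge\rho$, put $f_N=\rho_1+N\rho_1^2$. We say that $z$ and $z'$ are \emph{$N$-linked} if $|y-y'|\sim N\varpi$ and there are $|j|\sim N$, $a\sim1$ and $\nu$ such that
\begin{equation}\label{link}
|Z(z)|+|Z(z')|\lesssim\rho_1^2,\qquad|\nabla_{a,\nu}G_j|\lesssim f_N,\qquad|G_j|\lesssim\rho_1^2f_N .
\end{equation}
The following proposition is proved in the Appendix. In it, $c_1$ is a small constant.

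\begin{prop}\label{ker}
(a) If $N\rho\ge c_1$, then $\K_N$ has type $(\rho^{-1},\rho)$.

(b) If $N\rho<c_1$, then $\K_N$ is a sum of $O(\log\la)$ operators of types $(N\delta^{-1/2},\delta/N)$, with $\delta\lesssim1$.

(c) If $\vt\lesssim\la^{-1/9}$, then $\K_N$ has type $(\rho^{-1/2}\mu^{1/6},\rho)$.

(d) If $\vt\lesssim\la^{-1/9}$ and $N\rho_1^2\le1$, the kernel of $\K_N$ is negligible unless $z,z'$ are $N$-linked. The same holds for the operators in (b) when $\rho_1=1/N$.
\end{prop}

\begin{lemma}\label{tri}
Let $N\rho_1^2\lesssim\la^{-\ep}$ and $f=f_N$. Let $z_1,z_2$ be $N$-linked to $z_0$, with parameters $(j_i,a_i,\nu_i)$.

(a) If $z_1,z_2$ are $N'$-linked, with $\la^{20\ep}\le N'\lesssim N$, then $|\nu_1-\nu_2|\lesssim\rho_1$.

(b) If $|\nu_1-\nu_2|\lesssim\rho_1$, then $|j_1-j_2|-Cf\lesssim|t_1-t_2|/\varpi\lesssim|j_1-j_2|+f$.
\end{lemma}
\begin{proof}
Two links with a common point $z$ have parameters satisfying
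\begin{equation}\label{da}
|a-a'|\lesssim\rho_1^2+\vt|\nu-\nu'|,
\end{equation}
because $\partial_aZ\approx-1$ and $\partial_\nu Z=O(\vt)$. For linked points, $y-y'$ is almost parallel to the geodesics. So by \eqref{dW} and \eqref{M}, $\partial_\nu^2G_j$ is definite of size $N$ for all $(a,\nu)$, with the sign of $s-s'$. Also $\partial_a\partial_\nu G_j=O(1)$ and $\partial_a^2G_j=O(N)$.

(a) Order the three points by the value of $s$. Label the two inner sides $A,B$ and the outer side $C$, and orient them so that their $\nu$-Hessians are positive. Then
\[
G_C=G_A+G_B+\tfrac43na^{3/2}\quad\text{for some } n\in\mathbb Z .
\]
Let $d_A=|\nu_A-\nu_C|$. Taylor's formula, \eqref{link} and \eqref{da} give, at $(a_C,\nu_C)$,
\[
G_A\ge cN_Ad_A^2-C\rho_1^2,\qquad|\partial_aG_A|\lesssim f+d_A,
\]
and the same for $B$. Evaluating the identity and its $a$-derivative at this point, we get
\[
N_Ad_A^2+N_Bd_B^2\lesssim|n|+\rho_1^2,\qquad|n|\lesssim f+d_A+d_B .
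\]
Since $f=o(1)$ and $N_A,N_B\ge\la^{20\ep}$, this forces $n=0$. Hence $d_A+d_B\lesssim\rho_1$.

(b) Let $G=W_0(z_1)-W_0(z_2)+\frac43(j_1-j_2)a^{3/2}$, evaluated at $(a_1,\nu_1)$. By \eqref{link} and \eqref{da}, $|G|+|\partial_aG|\lesssim f$ and $|\partial_\nu G|\lesssim N\rho_1$. Put $d_s=|s_1-s_2|/\varpi$ and $d_Y=|Y_1-Y_2|/\theta$. The bounds on $Z$ show that $X$, and hence every slow function, changes by $O(\rho_1+\vt d_s+\vt d_Y)$ between $z_1$ and $z_2$.

By \eqref{dW}, the bound on $\partial_\nu G$ gives $d_Y\lesssim\rho_1+\vt d_s$. The bound on $\partial_aG$ then gives $d_s\sim|j_1-j_2|$ up to $O(f)$. Finally the bound on $G$ gives
\[
t_1-t_2=2(s_1-s_2)+\varpi\,O\big(d_Y+\theta^2(f+d_s+|j_1-j_2|)\big).\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{convex}}
Let $\K'$ have type $(A,B)$. Let $g_1,g_2$ be supported in a set of times that has density at most $f$ in every interval of length $N\varpi$. We interpolate to get an $L^{r'}\to L^r$ bound in space-time, and apply H\"older's inequality on these intervals. Since $\D^{1-2/r}(N\varpi)^{2/q}=\la^{2\gamma}$, the result is
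\begin{equation}\label{int}
|\langle\K'g_1,g_2\rangle|\lap\la^{2\gamma}A^{1-\frac2r}B^{\frac2r}f^{\frac2q-\frac2r}\|g_1\|_{L^{q'}L^{r'}}\|g_2\|_{L^{q'}L^{r'}} .
\end{equation}
In Proposition \ref{ker}(a),(b) we have $AB\lesssim1$, $B\lesssim1$ and $A^2B\lesssim\min(N,\rho^{-1})$. So \eqref{int} with $f=1$ proves \eqref{goal} for $r\le4$.

Two cases remain, both with $q=2$. They are $(d,r)=(3,\infty)$, where $2\beta_0=\frac19$, and $(d,r)=(4,6)$, where $2\beta_0=\frac1{27}$. Let $\la^{2\gamma}\LL(t_0)$ be the largest norm of $\K:L^2(I,L^{r'})\to L^2(I,L^r)$ over intervals $I\subset[0,1]$ of length $t_0$. We shall prove
\begin{equation}\label{rec}
\LL(t_0)\lesssim(\log\la)^C\LL(\la^{-\ep}t_0)+\la^{2\beta_0+C\ep}.
\end{equation}
Since $\LL(\la^{-C})\le1$ for large $C$, a bounded number of iterations then gives \eqref{goal}.

\emph{A set of large values.} We may assume $\LL(t_0)\ge1$. Take an almost extremal $u=T_\rho m^{1/2}F$ with $\|F\|=1$. By pigeonholing we find a set $\E$ on which $|u|\ge\alpha$, whose time slices have measure $\sim V$ for $t\in I_1\subset I$ and are empty otherwise, and such that
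\[
\LL(t_0)\le(\log\la)^C\LL_0,\qquad\LL_0=\la^{-2\gamma}\alpha^2V^{2/r}|I_1| .
\]
The numbers $\alpha,V,|I_1|$ lie between two powers of $\la$; for $r=\infty$ this uses $\nabla u=O(\la^C)$. For $\E'\subset\E$ and $g'=1_{\E'}u/|u|$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{HM}
\alpha^2|\E'|^2\le\langle\K g',g'\rangle,\qquad\|g'\|^2_{L^2L^{r'}}\lesssim|\E'|V^{1-2/r}.
\end{equation}
Apply this to $\E'=\E$, and cut $I$ into $\la^\ep$ intervals. If the pairs of equal or adjacent intervals dominate, then $\LL_0\lesssim\LL(\la^{-\ep}t_0)$. If the terms $|j|\lesssim\la^{20\ep}$ dominate, then $\LL_0\lap1$. Otherwise there are $N$, with $t_0\lap N\varpi$, and $|g_1|,|g_2|\le1_\E$ such that
\begin{equation}\label{dom}
\alpha^2|\E|^2\lap|\langle\K_Ng_1,g_2\rangle| .
\end{equation}
By \eqref{triv} and \eqref{int}, this implies $\LL_0\lap\la^{2\beta_0}$ unless $N\ge\la^{1/9}$ and $\rho\le\la^{-1/9}$. We assume these two inequalities. Since $N\lesssim1/\vt$ and $\rho\ge\rho_0$, we then have
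\begin{equation}\label{par}
\vt\lesssim\la^{-1/9},\qquad\mu N^3\lesssim\la,\qquad N\lesssim\la^{1/3-\ep}\rho,\qquad N\rho^2\lesssim\la^{-\ep}.
\end{equation}

\emph{Restriction to a cone.} If $d=3$, take $\rho_1=\rho$. If $d=4$, take $\rho_1=\max(\rho,1/N)$, and when $N\rho<c_1$ replace $\K_N$ in \eqref{dom} by one of the operators of Proposition \ref{ker}(b). Let $(A,B)$ be the type of the operator in \eqref{dom}, and let $f=f_N$.

The $L^2$ bound gives $\alpha^2|\E|\lap BN\varpi$. As $|I_1|\lap N\varpi$, this yields
\begin{equation}\label{one}
\LL_0\lap(\alpha^2/\D)^{1-2/r}B^{2/r}.
\end{equation}
The pointwise bound and Proposition \ref{ker}(d) provide a point $z_0$ such that the set $\E'$ of points of $\E$ that are $N$-linked to $z_0$ satisfies
\[
\alpha^2|\E|\lap A\D\,|\E'| .
\]

Partition $\E'$ according to the cube of side $\rho_1$ that contains the parameter $\nu$ of the link. On $\E'\times\E'$ only the $\K_{N'}$ with $N'\lesssim N$ matter. By Lemma \ref{tri}(a) they couple each part to $O(1)$ parts. By Lemma \ref{tri}(b) each part lives on a set of times of density $O(f)$ in intervals of length at least $\varpi$. The squares of the $L^2L^{r'}$ norms of the parts add up to at most $\|g'\|^2_{L^2L^{r'}}$. So \eqref{int} gives $\langle\K g',g'\rangle\lap\la^{2\gamma}\LL_1\|g'\|_{L^2L^{r'}}^2$, where
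\[
\LL_1=\rho^{-1/2}\mu^{1/6}f\gtrsim1\quad(d=3),\qquad\LL_1=1+\min(N,\rho^{-1})^{1/3}f^{2/3}\quad(d=4).
\]
With \eqref{HM} we get $\alpha^2|\E'|\lap\la^{2\gamma}\LL_1V^{1-2/r}$, and hence $\alpha^2\LL_0\lap A\D\LL_1$. Inserting this in \eqref{one}, we obtain
\[
\LL_0^2\lap A\LL_1\quad(d=3),\qquad\LL_0^5\lap A^2B\LL_1^2\quad(d=4).
\]

\emph{Conclusion.} We use \eqref{par} in each case.
\begin{itemize}
\item $d=3$, $N\rho<c_1$. Here $A=\rho^{-1/2}\mu^{1/6}$ and $f\sim\rho$, so $A\LL_1\sim\mu^{1/3}\lesssim\la^{1/3}\vt\lesssim\la^{2/9}$.
\item $d=3$, $N\rho\ge c_1$. Here $A=\rho^{-1}$ and $f\sim N\rho^2$, so $A\LL_1\sim(\mu N^3)^{1/6}(N\rho)^{1/2}\lesssim\la^{1/3}\rho\le\la^{2/9}$.
\item $d=4$, $N\rho<c_1$. Here $f\sim1/N$ and $\LL_1\sim1$, while $A^2B=N\le(N/\rho)^{1/2}\lesssim\la^{1/6}$.
\item $d=4$, $N\rho\ge c_1$. Here $f\sim N\rho^2$, so $A^2B\LL_1^2\lesssim\rho^{-1}+N^{4/3}\rho\lesssim\la^{1/6}+\la^{4/9}\rho^{7/3}\lesssim\la^{5/27}$.
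\end{itemize}
In every case $\LL_0\lap\la^{2\beta_0}$. This proves \eqref{rec}, Theorem \ref{convex} and Theorem \ref{main}(i).\qed

\section{Construction of the counterexamples}\label{counter}
We now prove (ii) and (iii), and may assume $r>4$. Take Fermi coordinates $y$ on $\partial\Omega$ along the geodesic through a gliding point, which we place at $y=0$. Let $K>0$ be the value of $\kappa$ there. For $\ell\le\ell_0$ we can use the parametrix of Section \ref{upper} in the slab $|y_1|\lesssim\ell$, with $\tilde k=k/K$ near the geodesic. On the geodesic, $\ell\varsigma=\int_0^s(\kappa/K)^{2/3}ds$.

Choose the Cauchy data $\phi_0=y'\cdot H+\frac12\mathsf a|y'|^2$ on $\{y_1=0\}$. For $E=H=0$, the ray starting at $(0,y')$ is at $(1+\mathsf ay_1+O(y_1^2))y'+O(|y'|^2)$. So along the geodesic $\langle dY_i,dY_k\rangle=(1-2\mathsf ay_1)\delta_{ik}+O(y_1^2)$. By \eqref{M} we can choose $\mathsf a\in\R$ so that, on the geodesic and for $\omega=0$,
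\begin{equation}\label{match}
\sM/\ell=2\varsigma\,\mathrm{Id}+O(\mathsf e),\qquad\mathsf e=\ell^2 .
\end{equation}
For a circular section of the cylinder, $\kappa$ is constant and $\phi_0=y'\cdot H+y_1(1-E-|H|^2)^{1/2}$. Then \eqref{match} holds with $\mathsf e=0$.

We take
\[
\vt=\Lambda^{-2/9},\qquad\text{so that}\quad\mu=\Lambda^{1/3},\quad\vt=\mu^{-2/3},\quad\Xi:=\mu\vt=\Lambda^{1/9},
\]
and we require $\Xi\,\mathsf e\lesssim1$. In general this allows $\ell=\la^{-1/21}$, and then $\Lambda\sim\la^{6/7}$. For the cylinder it allows $\ell=\la^{-\ep}$, and then $\Lambda\sim\la^{1-3\ep}$. By Lemma \ref{duh}(b), parts (ii) and (iii) follow from the next statement, since $\frac67\cdot\frac29=\frac4{21}$.

\begin{prop}
There is $w\ne0$ with $w|_{\partial\Omega}=0$ and $\Lambda^{\frac29(\frac14-\frac1r)}\|w\|_\ell\lap\N(w)$.
\end{prop}
\begin{proof}
Write $a=1+\vt p$ and $\nu=\vt(\xi_1,\xi'')$, where $\xi''$ is absent if $d=3$. With $c$ small, put
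\[
F_0=\chi_0(8(\tau/\la-1))\,\chi_0(p/c)\,\chi_0\big(\Xi(\xi_1-p/2)/c\big)\,\chi_0\big(\Xi^{1/2}|\xi''|/c\big),
\]
\[
F=F_0\sum_{j\in\mathbb Z}e^{ijL}=2\pi F_0\sum_k\delta(L-2\pi k).
\]
Let $w=U\chi_1^w\A_bF$, where $b$ does not depend on $\sigma$ near $\sigma=0$ and equals $1$ near the geodesic. Since $F$ is carried by the zeros of the Airy function, the boundary value of $w$ is negligible, and we subtract it off.

In the variables of \eqref{Ub} the zeros are spaced by $\sim\hbar/\vt$, and $\hbar\partial_a\U_b^*$ has the same form as $\U_b^*$. By Sobolev's inequality on intervals of length $\hbar$, the bounds \eqref{Ub} and \eqref{Ab} hold for the measure $F$, if $\|F\|$ is computed after spreading each mass over such an interval. This norm is $\sim\vt^{-1/2}\|F_0\|$. Hence $\|w\|_\ell\lap\|F_0\|$.

Let $u=\int e^{it\tau}w\,d\tau$. Fix $j$ with $0<-j\le c/\vt$. Let $G$, $G_a$, $G_\nu$ be the value and the derivatives of $W_0(z)+\frac43ja^{3/2}$ at $(a,\nu)=(1,0)$. Let $\E_j$ be the set of $z$ for which, at that point,
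\[
|Z|\le c\mu^{-2/3},\quad|G|\le c\mu^{-1},\quad|G_{\nu_1}|\le1,\quad|G_a+\tfrac12G_{\nu_1}|\le\Xi^{-1},\quad|G_{\nu''}|\le\Xi^{-1/2}.
\]
On $\E_j$, \eqref{dW} gives $Y=O(\theta\varpi)$ and $j\vt=-\varsigma/2+O(\vt)$. Since $\phi_0(0,\omega)=0$, we have $\partial_\omega^3\phi_0=O(\ell)$. By \eqref{match}, on the support of $F_0$,
\[
\mu\big(W_0+\tfrac43ja^{3/2}\big)=\mu G+\Xi\,(pG_a+\xi\cdot G_\nu)+\Xi\,\varsigma\,\big(|\xi|^2-\tfrac14p^2\big)+O(\Xi\,\mathsf e|\xi|^2+\Xi\vt).
\]
As $\xi_1-p/2=O(c/\Xi)$, the right side is $O(c)+o(1)$. Also $jL=\frac43j\mu_\tau a^{3/2}+j\frac\pi2+o(1)$.

On the support of $F_0$ we have $|Z|\lesssim c\mu^{-2/3}$. So the $\sigma$-integral may be restricted to $|\sigma|\lesssim\rho_0$, and it equals $2\pi\mu_\tau^{-1/3}b\,(Ai(0)+O(c)+o(1))$. Here the amplitude $b$ is elliptic and almost constant. In a term with index $j'\ne j$, the operator $\tau\partial_\tau$ applied to the phase gives a quantity of size $\mu|j-j'|$. These terms are therefore negligible.

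The support of $F_0$ has measure $\sim\la\vt(\theta\vt)^{d-2}\Xi^{-(d-1)/2}=\la\theta^{-1}(\la\ell)^{-(d-1)/2}$. With $\D=\la^d(\la\ell)^{-(d-1)/2}$, we conclude that on $\E_j$
\[
|u|^2\gtrsim\varpi\la^d\theta^3\mu^{-2/3}\|F_0\|_{L^1}^2\sim\mu^{1/3}\D\,\|F_0\|^2 .
\]

It remains to measure $\E_j$. Use the coordinates $(t/\varpi,X,s/\varpi,Y/\theta\varpi)$. Up to constants, and up to errors with gradient $o(1)$, the functions $Z$, $G_a$, $G_\nu$, $\theta^2G$ equal $X$, $s/\varpi$, $Y/\theta\varpi$, $(t-2s)/\varpi$. Hence, for $t$ in an interval of length $\sim\varpi$, the slice of $\E_j$ has measure
\[
\sim\theta\varpi\mu^{-2/3}\cdot\varpi\theta^2\mu^{-1}\cdot(\theta\varpi)^{d-2}\,\Xi^{-(d-1)/2}=\mu^{-2/3}\D^{-1}.
\]
As $j$ varies, these intervals lie in $[0,1]$ with $O(1)$ exceptions, have bounded overlap, and fill a set of measure $\sim\ell$. Therefore
\[
\|u\|_{L^qL^r}\gtrsim\mu^{\frac16-\frac2{3r}}\D^{\frac12-\frac1r}\ell^{\frac1q}\|F_0\|=\Lambda^{\frac29(\frac14-\frac1r)}\la^\gamma\|F_0\| .\qedhere
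\]
\end{proof}

\section{Appendix}
We prove Proposition \ref{ker}. A prime denotes evaluation at $(z',\sigma')$. The kernel of $\K_N$ is
\begin{equation}\label{KN}
\varpi\la^d\theta^3\int e^{i\mu_\tau(W-W')}\,m_N\,\chi_\rho(\sigma)\chi_\rho(\sigma')\,b\bar b'\,d\sigma\,d\sigma'\,da\,d\omega\,d\tau .
\end{equation}
The $L^2$ bounds in (a) and (c) follow from \eqref{T} and $|m_N|\lesssim N$. The factors $R^7$ that occur when $\rho_0\ge1$ are harmless, since $N\ge\la^{20\ep}$.

\subsection{Localization}\label{loc}
We have $\partial_aL\sim\mu$. By \eqref{dW}, integration by parts in $a$, in each term $e^{ijL}$, restricts us to $|\varsigma-\varsigma'|\sim N\vt$. Integration by parts in $\nu$ then restricts us to $|Y-Y'|\lesssim\theta\max(|y-y'|,N\varpi)$. Each integration gains $\mu N$. Since $\partial_S\varsigma\approx1$ and $\partial_Y\varsigma=O(1/K\ell)$, it follows that $|y-y'|\sim|s-s'|\sim N\varpi$. Integration by parts in $\tau$ gives $|t-t'|\lesssim N\varpi$.

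By \eqref{M}, $\sM-\sM'$ is definite of size $N\varpi$. So we may restrict $\nu$ to a ball of radius $O(1)$ around the point where $Y=Y'$. The cutoffs introduced here do not depend on $j$.

In what follows we apply stationary phase in $(a,\nu)$, with large parameter $\mu N$. Since
\[
\varpi\la^d\theta^3\cdot\la\theta^{d-2}(\mu N)^{-(d-1)/2}=\mu\D,
\]
this leaves $\mu\D$ times an integral in $(\sigma,\sigma')$.

\subsection{Summation over the gallery modes}
Use $n=\mu_\tau a^{3/2}$ as a variable in place of $\tau$. The function $m_N$ depends only on $n$, and $\int_{n\sim\mu}|m_N|\,dn\lesssim\mu$. So it suffices to estimate the integral for fixed $n$. Its phase is $na^{-3/2}(W-W')$, and
\[
W-W'=N\big(g_0(\nu)+g_1a\big)+O(1).
\]
Here $g_0$ has a definite Hessian, $g_1$ is a constant with $|g_1|\sim1$, and the last term contains all the dependence on $\sigma,\sigma'$. The function $a^{-3/2}(g_0+g_1a)$ has at most one critical point, where $a=a_c=-3g_0/g_1$. It is nondegenerate, the second derivative in $a$ being $-\frac12g_1a_c^{-5/2}$. Stationary phase leaves the phase
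\[
n\Big(a_c^{-3/2}\,\frac{\sigma^3-\sigma'^3}3+\text{an affine function of }(\sigma,\sigma')+O_{C^\infty}(1/N)\Big).
\]
For the central window, we bound the integral in $(\sigma,\sigma')$ by the measure of its support. This is $\lap\rho^2\lap(\mu\rho)^{-1}$. For the other windows, if $N\rho\ge C$ with $C$ large, the Hessian is nondegenerate of size $\rho$, and the integral is $O((\mu\rho)^{-1})$. In both cases the kernel is $\lap\D/\rho$. Since $\mu\rho^3\gtrsim1$, this is also $\lap\rho^{-1/2}\mu^{1/6}\D$.

\subsection{Summation over the reflections}
Now let $N\rho\le C$. Then $\Lambda_1=\mu_\tau/N^3\gtrsim\la^{3\ep}$, and we may put $e^{ij(L-\frac43\mu_\tau a^{3/2})}$ in the amplitude. Fix $\tau$ and $j$, and set
\[
u=N(\sigma-\sigma'),\qquad v=\tfrac12N(\sigma+\sigma'),\qquad\Psi=N^3\big(W-W'+\tfrac43ja^{3/2}\big).
\]
The phase is $\Lambda_1\Psi$, and its cubic terms are $uv^2+u^3/12$. If $c_1$, and then $c_0$, are small enough, $u$ is small on the support.

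The Hessian of $\Psi$ in $(a,\nu)$ is $N^4$ times a matrix that is block diagonal with definite blocks, up to $O(1/N)$. By \eqref{W}, its Schur complement in the Hessian with respect to $(a,\nu,u,v)$ is
\[
\begin{pmatrix}\mathsf b+u/2&2v\\2v&2u\end{pmatrix}+O(\vt),\qquad|\mathsf b|\sim1,
\]
where $\mathsf b$ does not depend on $(u,v)$. Eliminating $u$ as well, we obtain the Schur complement
\begin{equation}\label{H}
\HH=2u-\frac{4v^2}{\mathsf b+u/2}+O(\vt).
\end{equation}
The coefficient $\mathsf b$ and these error terms are bounded, with all derivatives, in $u,v,a,\nu$ and in the coordinates $(X,s/N\varpi,Y/\theta)$ of both points.

At a critical point in $(a,\nu,u)$ we have $2a=\mathsf cX+\mathsf c'X'+O(1/N)$ and $2ja^{1/2}=-(\varsigma-\varsigma')/\vt+O(1)$. So for given $z,z'$ only $O(1)$ values of $j$ contribute. By stationary phase in $(a,\nu)$ and then in $u$, the kernel is bounded by
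\begin{equation}\label{vint}
\D\,N\Lambda_1^{1/2}\,\Big|\int e^{i\Lambda_1\psi(v)}b_1(v)\,dv\Big|,
\end{equation}
where $b_1$ has bounded variation, and $\psi''=\HH$ along the curve of critical points. On this curve $du/dv=-2v/(\mathsf b+u/2)+O(\vt)$, and $(a,\nu)$ moves by $O(N^{-2})$ times the changes in $u$ and $\vt v$. Hence
\[
\psi'''=-\frac{12v}{\mathsf b+u/2}+O(|v|^3+\vt),\qquad\psi''''=-\frac{12}{\mathsf b+u/2}+O(v^2+\vt).
\]

If $c_1\le N\rho\le C$ and the window is not central, then $|v|\sim1$ and $|u|\lesssim c_0|v|$. So $|\psi''|\gtrsim1$, and \eqref{vint} is $\lesssim N\D\sim\D/\rho$. This completes (a).

If $N\rho<c_1$, then $|\psi''''|\sim1$, and van der Corput's lemma bounds \eqref{vint} by $(\mu N)^{1/4}\D$. If moreover $N\rho\gg\vt$ and the window is not central, then $|\psi'''|\sim N\rho$, and the bound is
\[
\rho^{-1/3}(\mu N)^{1/6}\D\le\rho^{-1/2}\mu^{1/6}\D .
\]
If instead $N\rho\lesssim\vt\lesssim\la^{-1/9}$, then $(\mu N)^{1/4}\lesssim\rho^{-1/2}\mu^{1/6}(\mu\vt^6)^{1/12}$ and $\mu\vt^6\lesssim\la\vt^9\lesssim1$. This proves (c).

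\subsection{Decomposition near the caustics}
We prove (b). Let $N\rho<c_1$, and put $\xi(z,\sigma,a,\nu)=(N^{-1}\partial_aW,\varpi\partial_\nu W)$. By \eqref{dW}, the map $(X,s/N\varpi,Y/\theta)\mapsto(\partial_\sigma W,\xi)$ is a diffeomorphism with bounded derivatives and bounded inverse. Let $\HH_0(\sigma,\sigma',a,\nu,\xi)$ be the value of $\HH$ at the points $z,z'$ determined by
\[
\partial_\sigma W=(\partial_\sigma W)'=0,\qquad\xi(z)=\xi,\qquad\xi(z')=\xi+(2ja^{1/2}/N,0).
\]
This function also has the form \eqref{H}. In particular $|\partial_\sigma\HH_0|\sim|\partial_{\sigma'}\HH_0|\sim N$.

Take a dyadic partition of unity by functions $\chi_\delta(\HH_0)$, supported in $|\HH_0|\sim\delta$ for $\delta_0<\delta\lesssim1$, and in $|\HH_0|\lesssim\delta_0$ for $\delta=\delta_0:=\la^\ep\Lambda_1^{-1/2}$. Multiply it by a fixed cutoff, equal to $1$ near the values of $(a,\nu,\xi)$ that occur. We quantize
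\[
\chi_\rho(\sigma)\chi_\rho(\sigma')\chi_\delta(\HH_0)
\]
as a pseudodifferential operator $\Pi_{\delta,j}$ in $(a,\nu)$, whose symbol takes values in integral operators on $L^2(d\sigma)$. The two Planck constants are $1/(\mu_\tau N)$ and $\varpi/\mu_\tau$, and both are $\lesssim\la^{-2\ep}\delta^2$.

By Schur's test, the symbol and its normalized derivatives have norm $O(\delta/N)$ on $L^2(d\sigma)$. By the Calder\'on--Vaillancourt theorem, $\|\Pi_{\delta,j}\|\lesssim\delta/N$. Let $\K_{N,\delta}$ be the sum over $j$ of the operators $T\,\Pi_{\delta,j}e^{ijL}T^*$, with the coefficients of $m_N$. Then $\K_N=\sum_\delta\K_{N,\delta}$. By \eqref{T}, the $L^2$ norm of $\K_{N,\delta}$ is $\lesssim N\varpi\cdot\delta/N$, as required.

For the pointwise bound, apply the transpose of $\Pi_{\delta,j}$ to $e^{i\mu_\tau W}b$. This inserts in \eqref{KN} the factor $\chi_\delta(\HH_0)$, taken at $\xi=\xi(z,\sigma,a,\nu)$, followed by terms of lower order of the same form and support. Since $\Lambda_1\delta^2\gtrsim\la^{2\ep}$, the localization and the stationary phase expansions above remain valid. We arrive at \eqref{vint}, where $b_1$ is now a finite sum of functions of bounded variation multiplied by $\delta^k\chi_\delta^{(k)}(\HH_0)$.

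Along the critical curve, \eqref{H} shows that $|d^2\HH_0/dv^2|\sim1$. So $b_1$ still has bounded variation. On that curve the required relation between $\xi(z)$ and $\xi(z')$ holds, and $\partial_\sigma W=-(\partial_\sigma W)'=\psi'/2N^2$. Therefore
\[
\HH_0=\psi''+O(|\psi'|).
\]
For $\delta>\delta_0$ it follows that $|\psi'|+|\psi''|\gtrsim\delta$ on the support of $b_1$. Since $\psi''''\ne0$, this support is covered by $O(1)$ intervals on which $\psi'$ is monotone and one of $|\psi'|,|\psi''|$ is $\gtrsim\delta$. Van der Corput's lemma bounds the integral by $(\Lambda_1\delta)^{-1/2}$, and \eqref{vint} by $N\delta^{-1/2}\D$. For $\delta=\delta_0$ the fourth derivative gives $N\Lambda_1^{1/4}\D\lap N\delta_0^{-1/2}\D$. This proves (b).

\subsection{Support of the kernel}
In (d) we have $N\le\rho^{-2}\le\mu$, so the phase of the $j$-th term may be taken to be $\mu_\tau(W-W'+\frac43ja^{3/2})$. We also have $\rho\ge\mu^{-1/3}\gtrsim\vt^2$. Split the domain of $(a,\nu)$ into cubes of side $\rho_1^2$. On such a cube $Z$ varies by $O(\rho_1^2)$, and $\nabla G_j$ varies by $O(f_N)$.

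If the first condition in \eqref{link} fails on a cube, we integrate by parts in $\sigma$ or $\sigma'$. If it holds, the phase divided by $\mu_\tau$ differs from $G_j$ by $O(\rho_1^3)$, and its gradient in $(a,\nu)$ differs from $\nabla G_j$ by $O(\rho_1)$. We then integrate by parts in $(a,\nu)$ if the second condition fails, and in $\tau$ if the third one fails. Each integration gains at least $\mu\rho^3\ge\la^{3\ep}$.

For $\K_{N,\delta}$ and $\rho_1=1/N$, the amplitude also varies on the scale $\delta/N$ in $\sigma,\sigma'$ and on the scale $\delta$ in $(a,\nu)$. The gain is then at least $\min(\mu\rho^3,\Lambda_1\delta)\gtrsim\la^\ep$. This proves (d).\qed

\end{document}
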